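\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Families of modular $(\varphi,\Gamma)$-modules and bounded ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\G}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\OF}{{\mathcal O}_F}
\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\Es}{E^{\rm sep}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\pf}{{\sc Proof:} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\maketitle

\begin{abstract} Let $F/\Qp$ be a finite extension. We show that a deformation in
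characteristic $p$ of a modular representation of ${\rm Gal}(\overline{F}/F)$ comes from an
algebraic family of \'etale $(\varphi,\Gamma)$-modules if and only if some upper
ramification group acts trivially on it. Each ramification group cuts out a closed substack
of finite type in the mod $p$ moduli stack of $(\varphi,\Gamma)$-modules, and these
substacks exhaust it. As a consequence, the union of the special fibres of all crystalline
deformation rings of a given representation is the deformation space of an explicit quotient
of the Galois group. We then determine, by a slope condition, which one-parameter families of
$(\varphi,\Gamma)$-modules have a limit. This classifies the Galois representations of finite
conductor with coefficients in a local field of characteristic $p$. The rank, the prime $p$
and the field $F$ are arbitrary.
\end{abstract}

\tableofcontents

\vspace{1cm}

Let $F$ be a finite extension of $\Qp$ with ramification index $e$, residue field $\Fq$ and
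absolute Galois group $\G_F$. Let $k/\Fq$ be a finite extension and let $d\ge1$. We write $\X$
for the moduli stack over $k$ of \'etale $(\varphi,\Gamma)$-modules of rank $d$, constructed by
Emerton and Gee \cite{eg}, in its Lubin-Tate form \cite{pham}. Its points over finite
$k$-algebras are $\G_F$-representations. Its algebraic families, however, are not families of
$\G_F$-representations: extensions of characters can degenerate into irreducible
representations, or into extensions of other characters. Such degenerations determine the
irreducible components of $\X_{\rm red}$ on which a representation lies, that is, its geometric
Serre weights. For $d=2$ and unramified $F$, Grosse-Kl\"onne \cite{gk} constructs them along
selected paths.

{\bf (1)} We answer the following questions, for all $d$ and all $F$.

(a) Which deformations of a $\G_F$-representation are germs of algebraic families?

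(b) Which Galois theoretic condition singles out $\X_{\rm red}$, or equivalently the union of
the special fibres of the crystalline deformation rings?

(c) Which one-parameter families of $(\varphi,\Gamma)$-modules have a limit?

{\bf (2)} Let $\G_F^u$ denote the ramification groups in the upper numbering, and let
$\G_F^{u+}$ be the closure of $\bigcup_{s>u}\G_F^s$. The {\it conductor} of a representation
$\rho$ is
$$c(\rho)=\inf\{u\ge0\,|\,\rho(\G_F^{u+})=1\}\in[0,\infty].$$
Put
$$u_0=\lceil\log_2d\rceil\,\frac{pe}{p-1}.$$

(a) A $(\varphi,\Gamma)$-module ${\bf D}$ over a $k$-algebra $R$ is a module over
$R((t))=R[[t]][t^{-1}]$. No completion is taken, even if $R$ carries a topology. If $R$ is a
complete Noetherian local ring with finite residue field, the reductions of ${\bf D}$ modulo the
powers of the maximal ideal yield a $\G_F$-representation $V({\bf D})$ over $R$.

\begin{thmA} (i) For such $R$, the functor ${\bf D}\mapsto V({\bf D})$ is an equivalence between
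$(\varphi,\Gamma)$-modules over $R$ and continuous $\G_F$-representations of finite conductor on
finite free $R$-modules.

(ii) For each $u\ge0$ there is a unique closed substack $\X^{\le u}$ of $\X$ whose points over
finite $k$-algebras are the representations of $\G_F/\G_F^{u+}$. It is an algebraic stack of
finite type over $k$. We have $\X=\bigcup_u\X^{\le u}$, and $\X_{\rm red}\subset\X^{\le u}$ for
$u\ge u_0$.
\end{thmA}

Thus the ramification filtration of $\G_F$ accounts for the formal structure of $\X$. The
conductor is lower semicontinuous in algebraic families, although the restriction to inertia of
the semisimplification can jump.

(b) For the next statement let $k$ be the residue field of a $p$-adic coefficient field which
contains all conjugates of $F$.

\begin{thmB} Let $\rb:\G_F\to\GL_d(k)$ be continuous, let $u\ge u_0$, and let $R_{\rb}^{\le u}$
be the universal framed deformation $k$-algebra of $\rb$ as a representation of
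$\G_F/\G_F^{u+}$. Then $R_{\rb}^{\le u}$ is equidimensional of dimension
$d^2+[F:\Qp]\,d(d-1)/2$. As a set, its spectrum is the union of the special fibres of all framed
crystalline deformation rings of $\rb$.
\end{thmB}

Crystalline deformation rings are defined by a closure operation from characteristic zero, and
their special fibres come without a deformation theoretic description, cf. section 1.5 of
\cite{eg}. Theorem B supplies one for their union.

(c) Let $L=\kappa((\tau))$ for a field $\kappa\supset k$, with valuation $\nu$. The {\it degree}
of a $(\varphi,\Gamma)$-module over $L$ is the valuation of the lowest non-zero $t$-coefficient
of $\det\varphi$. We call the module {\it weakly admissible} if it has degree $0$ and all its
subobjects have degree $\ge0$.

\begin{thmC} (i) A $(\varphi,\Gamma)$-module over $L$ is the generic fibre of a
$(\varphi,\Gamma)$-module over $\kappa[[\tau]]$ if and only if it is weakly admissible. The
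latter module is unique up to isogeny.

(ii) If $\kappa$ is finite, the weakly admissible $(\varphi,\Gamma)$-modules over $L$ form a
category equivalent to that of continuous $\G_F$-representations of finite conductor on finite
dimensional $L$-vector spaces.
\end{thmC}

For a family of successive extensions of characters, the condition in (i) is a finite list of
linear inequalities in the valuations of the Frobenius parameters. If $\kappa$ is finite, the
limits of the family are the reductions of the lattices in the representation provided by (ii).

Statement (ii) can also be read without reference to moduli. By \cite{cg} and \cite{gr} 6.6, a
representation has infinite conductor exactly if the field it cuts out has perfectoid
completion. For $p$-adic coefficients, Sen \cite{sen} proved that this is so as soon as the image
of inertia is infinite. For coefficients in $L$ this fails, and (ii) classifies the
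representations whose field is not perfectoid.

{\bf (3)} That lattices of bounded height force bounded ramification goes back to Fontaine
\cite{fo}. Caruso and Liu \cite{cl} proved such bounds for torsion semistable representations,
and a variant of their method is used in \cite{eg}. So the finiteness of $c(V({\bf D}))$ in
Theorem A follows a known pattern. What we add is the converse, and the closedness of the
condition $c\le u$ for each individual $u$. The comparison of $\X_{\rm red}$ with crystalline and
semistable deformation rings is due to \cite{eg}; see \cite{egpz} for a recent application.
Explicit descriptions of the components of $\X_{\rm red}$ are known for $d=2$ (\cite{cegs},
\cite{gk}) and for generic weights over unramified fields (\cite{llhlm}).

We measure ramification by the radius of convergence of the Taylor series attached to a
$\varphi$-module. The underlying principle, that ramification is governed by the splitting of
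covers of discs, is that of Deligne \cite{de} and Abbes--Saito \cite{as}. Abrashkin \cite{ab}
uses the connection on a $\varphi$-module to describe the ramification of certain small
representations. The higher derivatives we use are those which Katz attached to Frobenius divided
sheaves, see \cite{gi}. Theorem C is modelled on the theorem of Colmez and Fontaine \cite{cf}.
Its proof follows the strategy of Kisin \cite{ki} and rests on Kedlaya's slope theorem \cite{ke}.
Hartl \cite{ha} treats a related problem for local shtukas.

Theorem A (ii) and Theorem B use the structure theorems of \cite{eg}. Theorem A (i) and Theorem C
are independent of them.

{\bf (4)} Section \ref{low} illustrates the results for $d\le2$. In section \ref{cond} we read
off the conductor of a representation from its $(\varphi,\Gamma)$-module, and show that a bound on
it is a closed condition. Section \ref{alg} contains the proofs of Theorems A and B. Its main
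step is that a bound on the conductor makes the $\psi$-operators uniformly contracting. Theorem C
is proven in section \ref{lim}.

{\bf (5)} We characterize the limit of a weakly admissible family, but we do not compute it. In
particular, for $d>2$ we give no combinatorial list of limits like the one which \cite{gk}
provides for $d=2$.\\

{\bf Notations:} Fix a uniformizer $\pi$ of $F$ and a Lubin-Tate group for $\pi$ with coordinate
$t$. Let $F_\infty/F$ be the Lubin-Tate extension, with group $\Gamma=\OF^\times$. Its field of
norms is $E=\Fq((t))$. The group $\G_F$ acts on $\Es$, with ${\rm Gal}(\Es/E)=\G_{F_\infty}$,
and $\gamma\in\Gamma$ acts on $E$ by $\gamma t=[\gamma](t)$. Let $v$ be the valuation with
$v(t)=1$ on a completed algebraic closure $C$ of $E$. For
$\gamma\in1+\pi^n\OF^\times$ with $n\ge1$ we have $v(\gamma t-t)=q^n$.

Ramification groups are numbered as in \cite{se}, so $\G_F^0$ is the inertia group. Herbrand's
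function $\psi$ is written $\Psi$. We abbreviate $\Psi=\Psi_{F_\infty/F}$; it is linear between
integers and $\Psi(n)=q^n-1$. For $u\ge0$ we have $\Gamma^{u+}=1+\pi^{\lfloor u\rfloor+1}\OF$,
hence
\begin{gather}v(\gamma t-t)>\Psi(u)+1\quad\mbox{ for }\gamma\in\Gamma^{u+}.\label{move}\end{gather}

For a $k$-algebra $A$ let $\varphi$ and $\Gamma$ act $A$-linearly and continuously on $A((t))$,
with $\varphi t=t^q$. A {\it $\varphi$-module over $A$} is a finite projective $A((t))$-module
${\bf D}$ with a semilinear map $\varphi$ inducing $\varphi^*{\bf D}\cong{\bf D}$. A {\it
$(\varphi,\Gamma)$-module over $A$} has in addition a semilinear $\Gamma$-action which commutes
with $\varphi$ and is continuous for the $t$-adic topology.

Let $B$ be a finite $k$-algebra. By Fontaine and Kisin--Ren (see \cite{sch}),
$$V\longmapsto{\bf D}(V)=(\Es\otimes_{\Fq}V)^{\G_{F_\infty}}$$
is an equivalence from $\G_F$-representations on finite projective $B$-modules to
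$(\varphi,\Gamma)$-modules over $B$. It is compatible with duals and base change, and
$\Es\otimes_E{\bf D}(V)=\Es\otimes_{\Fq}V$. We write $V(\cdot)$ for a quasi-inverse. For
$x\in\Es\otimes_{\Fq}V$ let $v(x)$ be the least valuation of a coordinate of $x$ with respect to
an $\Fq$-basis of $V$. Then $v$ is $\G_F$-invariant, and
$$v(\varphi x)=q\,v(x),\qquad v(ax)\ge v(a)+v(x),\qquad v\langle x^*,x\rangle\ge v(x^*)+v(x)$$
for $a\in\Es\otimes B$ and $x^*\in\Es\otimes V^\vee$. On $B((t))$ it is the $t$-adic order.

\section{The cases $d=1$ and $d=2$}
\label{low}

Nothing in this section is used later.\\

\underline{(1) Characters.} A character of $\G_F$ with values in a complete local $k$-algebra $R$
corresponds to a pair $a\in R^\times$, $\chi:\Gamma\to R^\times$. The formulae $\varphi x=ax$ and
$\gamma x=\chi(\gamma)x$ define actions on $R((t))x$. The action of $\Gamma$ is $t$-adically
continuous exactly if $\chi$ has open kernel. By class field theory this means that the conductor
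is finite.\\

\underline{(2) The failure of Sen's theorem.} Let $L=k((\tau))$ and let $\mu:\G_F\to L^\times$ be
unramified, with value $1+\tau$ on Frobenius. There is a non-split extension of the trivial
character by $\mu$. The image of inertia is a non-zero subgroup of $L$ stable under
multiplication by $1+\tau$, so it is infinite. Still the conductor is at most $pe/(p-1)$, by Lemma
\ref{thick}.\\

\underline{(3) Families of extensions.} For unramified $F$, section 4 of \cite{gk} writes down
families of rank two, depending on two invertible parameters $\alpha,\beta$ and on the coordinates
of an extension class. They have a basis $\lambda_x,\lambda_y$ in which $\lambda_x$ spans a
subobject and
$$\varphi\lambda_x=\alpha^{-1}\lambda_x,\qquad
\varphi\lambda_y\equiv\beta^{-1}\lambda_y\quad\mbox{modulo }\lambda_x.$$
Let all parameters take values in $L$, and assume that the resulting extension ${\bf D}$ is
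non-split. Then $\lambda_x$ spans its only subobject of rank one. By Theorem C, the family has a
limit at $\tau=0$ if and only if
$$\nu(\alpha)+\nu(\beta)=0\quad\mbox{ and }\quad\nu(\alpha)\le0.$$
There is no condition on the valuations of the coordinates of the extension class. The paths in
sections 5 and 6 of \cite{gk} have $\nu(\alpha)=-1$ and $\nu(\beta)=1$.

If $\nu(\alpha)=-\nu(\beta)<0$, then ${\bf D}$ has no weakly admissible subobject of rank one. So
the representation $\G_F\to\GL_2(L)$ attached to this family of reducible objects is irreducible.
Its conductor is at most $pe/(p-1)$.

\section{The conductor of a $(\varphi,\Gamma)$-module}
\label{cond}

\subsection{Taylor series and ramification}

As $\Es/E$ is formally \'etale, the map $f(t)\mapsto f(t+Z)$ on $E$ extends uniquely to a ring
homomorphism
$$\theta:\Es\longrightarrow\Es[[Z]],\qquad
\theta(y)=\sum_{m\ge0}\partial_m(y)Z^m\quad\mbox{ with }\partial_0={\rm id}.$$
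It is $\overline{\mathbb F}_q$-linear, and the $\partial_m$ preserve each finite subextension
$E'/E$. For $m<q^N$ the map $\partial_m$ is linear over the subfield of $q^N$-th powers. In
particular it is continuous on $E'$. For $w\ge0$ put
$$v_w\Big(\sum_my_mZ^m\Big)=\inf_m\big(v(y_m)+m(w+1)\big).$$
The series with $v_w>-\infty$ form a ring. They converge on the open disc
$\{z\in C\,|\,v(z)>w+1\}$.

Let $E'/E$ be a finite Galois extension with group $\cH$, ramification index $e'$, residue field
$k'$ and uniformizer $\varpi$. Let $c(E'/E)$ be the least $w\ge0$ with $\cH^{w+}=1$.

\begin{lem}\label{taylor} Let $w\ge0$ and put $r=(\Psi_{E'/E}(w)+1)/e'$.

(a) If $w\ge c(E'/E)$, then $v_w(\theta\varpi-\varpi)\ge r$, and $v_w(\theta y)\ge v(y)$ for all
$y\in E'$.

(b) If $v_w(\theta\varpi)>-\infty$, then $w\ge c(E'/E)$.
\end{lem}

\pf Write $t=f(\varpi)$ with $f\in k'[[Y]]$. By Weierstrass preparation, $f(Y)-T$ is a unit of
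$k'[[T,Y]]$ times a distinguished polynomial $P(T,Y)$ of degree $e'$ in $Y$. The roots of
$P(t,Y)$ are the $\sigma\varpi$ with $\sigma$ in the inertia group $\cH_0$. Hence
\begin{gather}g(Y):=f(\varpi+Y)-t=\sum_{j\ge1}g_jY^j
=({\rm unit})\cdot\prod_{\sigma\in\cH_0}\big(Y-(\sigma\varpi-\varpi)\big)\label{prod}\end{gather}
in ${\mathcal O}_{E'}[[Y]]$. For $s>0$ put
$$N(s)=\min_j(v(g_j)+js)=\sum_{\sigma\in\cH_0}\min\{s,v(\sigma\varpi-\varpi)\}.$$
By \cite{se} IV \S3 Lemma 3 we have $N(r)=w+1$. Moreover $N(s)\le v(g_1)+s$, with equality if and
only if $s\ge v(\sigma\varpi-\varpi)$ for all $\sigma\ne1$ in $\cH_0$. Therefore
\begin{gather}w\ge c(E'/E)\quad\Longleftrightarrow\quad N(r)=v(g_1)+r.\label{crit}\end{gather}
Put $Y(Z)=\theta\varpi-\varpi=\sum_{m\ge1}y_mZ^m$. Applying $\theta$ to $t=f(\varpi)$ gives
$g(Y(Z))=Z$.

(a) Here $v(g_j)+jr\ge v(g_1)+r=w+1$ for all $j$. We claim $v(y_m)\ge r-m(w+1)$. For $m=1$ use
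$y_1=g_1^{-1}$. For $m>1$, the element $-g_1y_m$ is the coefficient of $Z^m$ in
$\sum_{j\ge2}g_jY(Z)^j$. By induction its valuation is at least
$\min_j(v(g_j)+jr)-m(w+1)$, and the claim follows.

As $r\ge v(\varpi)$, the series $\theta(\varpi)/\varpi\in1+ZE'[[Z]]$ and its inverse have
$v_w\ge0$. Expanding $y$ as a Laurent series in $\varpi$ gives the second inequality.

(b) Apply $\theta$ to $P(t,\varpi)=0$ and evaluate at $z$ with $v(z)>w+1$. We find that
$\varpi+Y(z)$ is a root of $P(t+z,Y)$. Thus $v(Y(z))>0$ and $g(Y(z))=z$. So $Y(Z)/Z$ has no zero
on the disc, and hence has constant valuation there. This means that $s=v(Y(z))$ equals
$v(z)-v(g_1)$. For all but finitely many values of $v(z)$, formula (\ref{prod}) gives
$v(z)=N(s)$, hence $N(s)=v(g_1)+s$. Let $v(z)$ tend to $w+1$. Then $s$ tends to $r$, and we
conclude with formula (\ref{crit}).\eop

Now assume that $E'$ is stable under $\G_F$, and put $\G=\G_F/{\rm Gal}(\Es/E')$. This is an
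extension of $\Gamma$ by $\cH$. It is the Galois group of an arithmetically profinite extension of
$F$ with field of norms $E'$. By \cite{wi} 3.3, the field of norms is compatible with ramification
in the following sense. For $s>0$,
\begin{gather}\cH\cap\G^s=\cH^{\Psi(s)},\label{w1}\\
\G^s=\{\sigma\in\G\,|\,\sigma|_{k'}={\rm id},\
e'v(\sigma\varpi-\varpi)\ge\Psi_{E'/E}(\Psi(s))+1\}.\label{w2}\end{gather}

\begin{lem}\label{acts} Let $u\ge0$ and assume $w=\Psi(u)\ge c(E'/E)$. Each $\sigma\in\G^{u+}$,
with image $\gamma\in\Gamma^{u+}$, acts on $E'$ by
$\sigma(y)=\sum_m(\gamma t-t)^m\partial_m(y)$.
\end{lem}

\pf By formula (\ref{move}) and Lemma \ref{taylor} (a), the right hand side defines a ring
homomorphism $\sigma':E'\to E'$. It fixes $k'$, it restricts to $\gamma$ on $E$, and
$v(\sigma'\varpi-\varpi)>r$. So $\sigma'\in\sigma\cH$, and $\sigma'\in\G^{u+}$ by formula
(\ref{w2}). By formula (\ref{w1}) we have $\cH\cap\G^{u+}=1$, hence $\sigma'=\sigma$.\eop

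\subsection{A criterion}

Let $A$ be a $k$-algebra. On $A((t))$ put $\partial_m(\sum a_it^i)=\sum\binom{i}{m}a_it^{i-m}$.
For $m<q^N$ this operator is linear over $\varphi^N(A((t)))$. If ${\bf D}$ is a $\varphi$-module
over $A$, then $(\varphi^N)^*{\bf D}\cong{\bf D}$, so we may define $\partial_m$ on ${\bf D}$ by
$$\partial_m(a\,\varphi^Nx)=\partial_m(a)\,\varphi^Nx\qquad(a\in A((t)),\ x\in{\bf D},\ m<q^N).$$
This is independent of $N$ and commutes with base change. For ${\bf D}={\bf D}(V)$ it is the
restriction of $\partial_m\otimes1$ on $\Es\otimes V$, because $\varphi$ raises coordinates to the
$q$-th power.

\begin{pro}\label{criterion} Let $V$ be a representation over a finite $k$-algebra $B$. Let
$u\ge0$ and $w=\Psi(u)$. Consider, for $x\in{\bf D}(V)$, the identity
\begin{gather}\gamma x=\sum_{m\ge0}(\gamma t-t)^m\partial_m(x)\quad\mbox{ for all }
\gamma\in\Gamma^{u+}.\label{T}\end{gather}
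The following are equivalent:

(i) $c(V)\le u$.

(ii) Each $x\in{\bf D}(V)$ satisfies $v(\partial_mx)\ge v(x)-m(w+1)$ for all $m$, and satisfies
(\ref{T}).

(iii) Each $x$ in some set of $B((t))$-generators of ${\bf D}(V)$ satisfies
$\inf_m(v(\partial_mx)+m(w+1))>-\infty$, and satisfies (\ref{T}).
\end{pro}

\pf Let $E'/E$ be the extension cut out by $V|_{\G_{F_\infty}}$. Then $\G$ acts on $V$, its
subgroup $\cH$ acts faithfully, and ${\bf D}(V)=(E'\otimes V)^{\cH}$. Generators of ${\bf D}(V)$
generate $E'\otimes V$ over $E'\otimes B$. So if $1\otimes\sigma$ fixes them, for some
$\sigma\in\G$, then $\sigma$ acts trivially on $V$.

We first show that each of the three conditions implies $w\ge c(E'/E)$. For (i) this is formula
(\ref{w1}). As (ii) implies (iii), it remains to consider (iii). If $\sigma\in\cH$ fixes all
coordinates of the generators, then $1\otimes\sigma$ fixes the generators, so $\sigma=1$. Thus
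these coordinates generate $E'$ as an $E$-algebra. They lie in the $E$-subalgebra
$\{y\,|\,v_w(\theta y)>-\infty\}$, which is therefore all of $E'$. Now apply Lemma
\ref{taylor} (b). Observe that (\ref{T}) was not used here.

So assume $w\ge c(E'/E)$. Then the inequality in (ii) holds by Lemma \ref{taylor} (a). The map
$\G^{u+}\to\Gamma^{u+}$ is surjective. Let $\sigma\in\G^{u+}$ have image $\gamma$. The left hand
side of (\ref{T}) is $(\sigma\otimes\sigma)x$. By Lemma \ref{acts} the right hand side is
$(\sigma\otimes1)x$. Hence (\ref{T}) holds for all $x$, or for a set of generators, if and only if
$\G^{u+}$ acts trivially on $V$.\eop

\subsection{The conductor in families}

Let ${\bf D}$ be a $(\varphi,\Gamma)$-module over an arbitrary $k$-algebra $A$. Choose finitely
many $b_i\in{\bf D}$ and $b_i^*\in{\bf D}^\vee$ with $x=\sum_i\langle b_i^*,x\rangle b_i$ for all
$x\in{\bf D}$. Then the $b_i^*$ generate ${\bf D}^\vee$. Choose an integer $h\ge0$ such that, for
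all $j$,
$$\varphi b_j\in\sum_it^{-h}A[[t]]\,b_i,\qquad\varphi b_j^*\in\sum_it^{-h}A[[t]]\,b_i^*,\qquad
b_j\in\sum_it^{-h}A[[t]]\,\varphi b_i.$$
Let $A\to B$ be a homomorphism to a finite $k$-algebra. In the base change ${\bf D}_B$, the number
$\mu=\min_jv(b_j)$ satisfies $q\mu\ge\mu-h$, and likewise for the $b_j^*$. So, uniformly in $B$,
\begin{gather}v(b_j)\ge-h,\qquad v(b_j^*)\ge-h.\label{unif}\end{gather}

\begin{thm}\label{closed} (a) For each $u\ge0$ there is an ideal $I_u\subset A$ with the following
property. A homomorphism $A\to B$ to a finite $k$-algebra kills $I_u$ if and only if
$c(V({\bf D}_B))\le u$.

(b) There is some $u$ such that $c(V({\bf D}_B))\le u$ for all such $A\to B$.
\end{thm}

\pf (a) Put $w=\Psi(u)$. Let $I'$ be generated by the coefficients of $t^l$ in
$\langle b_i^*,\partial_mb_j\rangle$, for all $i,j,m$ and all $l<-2h-m(w+1)$. By formula
(\ref{move}), for $\gamma\in\Gamma^{u+}$ the series
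$$\langle b_i^*,\gamma b_j\rangle-\sum_m(\gamma t-t)^m\langle b_i^*,\partial_mb_j\rangle$$
converge in $(A/I')((t))$. Let $I_u/I'$ be generated by all their coefficients.

If $c(V({\bf D}_B))\le u$, then $I_u$ maps to zero by Proposition \ref{criterion} (ii) and formula
(\ref{unif}). If $I_u$ maps to zero, then $v(\partial_mb_j)\ge-3h-m(w+1)$ in ${\bf D}_B$, and the
$b_j$ satisfy (\ref{T}). So Proposition \ref{criterion} (iii) holds.

(b) By iteration, $b_j\in\sum_it^{-hq^N}A[[t]]\,\varphi^Nb_i$ for all $N$. Given $m\ge1$, take $N$
with $q^{N-1}\le m<q^N$. In ${\bf D}_B$ we get
$$v(\partial_mb_j)\ge-m-2hq^N\ge-m(w_1+1)\quad\mbox{ with }w_1=2hq.$$
Let $V=V({\bf D}_B)$, and let $E'$ and $\G$ be as in the proof of Proposition \ref{criterion}. As
seen there, $c(E'/E)\le w_1$.

Choose an integer $u$ such that $q^u>w_1+1$ and such that
$(\gamma-1)b_j\in\sum_it^{2h+1}A[[t]]\,b_i$ for all $j$ and all $\gamma\in\Gamma^{u+}$. This is
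possible by continuity. Increase $u$ until also $q^u-w_1-1>h$. The choice does not depend on $B$.

Let $\sigma\in\G^{u+}$ have image $\gamma$. Then $(\sigma\otimes\sigma)b_j-b_j=(\gamma-1)b_j$ has
valuation $>h$. By Lemma \ref{acts}, so has
$$(\sigma\otimes1)b_j-b_j=\sum_{m\ge1}(\gamma t-t)^m\partial_mb_j.$$
Hence $v((1\otimes\sigma-1)b_j)>h$. Any $y\in V$ can be written as
$y=\sum_j\langle b_j^*,y\rangle b_j$ in $E'\otimes V$, with $v\langle b_j^*,y\rangle\ge-h$. It
follows that $v(\sigma y-y)>0$. But non-zero elements of $V$ have valuation $0$, so
$\sigma y=y$.\eop

{\bf Remark:} In particular, over a base of finite type, the closed points at which the conductor
is at most $u$ form a Zariski closed set. The same then holds after composing with any algebraic
representation of $\GL_d$. A limit is never more deeply ramified than the members of the family.

\section{From representations of finite conductor to algebraic families}
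\label{alg}

\subsection{Algebraization}

Let $R$ be a complete Noetherian local $k$-algebra with maximal ideal ${\mathfrak m}$ and finite
residue field. Put $R_n=R/{\mathfrak m}^n$. Then $R((t))\otimes_RR_n=R_n((t))$, and $R((t))$ is
the subring of $\varprojlim R_n((t))$ of sequences whose $t$-adic orders are bounded below.

\begin{lem}\label{const} Let $J\subset R((t))$ be an ideal which is generated by $\varphi(J)$.
Then $J$ contains the $t$-coefficients of each of its elements.
\end{lem}

\pf For each $N$ we have $J=\bigoplus_{0\le j<q^N}t^j\varphi^N(J)$. So if $\sum_ia_it^i\in J$, then
for each $j\in{\mathbb Z}$ the partial sum over all $i\equiv j$ modulo $q^N$ lies in $J$. For large
$N$ this partial sum belongs to $a_jt^j+t^{j+q^N}R[[t]]$. Thus $a_j$ lies in the $t$-adic closure
of $J\cap R[[t]]$. This ideal is closed, by Krull's intersection theorem.\eop

\begin{thm}\label{equiv} The functor ${\bf D}\mapsto V({\bf D})=\varprojlim V({\bf D}_{R_n})$ is an
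equivalence between $(\varphi,\Gamma)$-modules over $R$ and continuous $\G_F$-representations of
finite conductor on finite free $R$-modules.
\end{thm}

\pf The conductor of $V({\bf D})$ is finite by Theorem \ref{closed} (b).

For full faithfulness it suffices, by passing to internal Homs, to show that
${\bf D}^{\varphi=1,\Gamma}\to V({\bf D})^{\G_F}$ is bijective. It is injective since ${\bf D}$
embeds into $\varprojlim{\bf D}_{R_n}$. An element of $V({\bf D})^{\G_F}$ gives a compatible system
of invariant elements $x_n\in{\bf D}_{R_n}$ with $v(x_n)\ge0$. By formula (\ref{unif}) we have
$\langle b_i^*,x_n\rangle\in t^{-h}R_n[[t]]$. So $(x_n)_n$ lies in ${\bf D}$.

Now let $V$ be free of rank $d$ with $c(V)\le u$. Put $W=\Psi(u)+1$ and
${\bf D}_n={\bf D}(V/{\mathfrak m}^nV)$. The transition maps are surjective and do not decrease
$v$. For $x=(x_n)_n\in\varprojlim{\bf D}_n$ put $v(x)=\inf_nv(x_n)$. Define
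$${\bf D}^+=\{x\,|\,v(x)\ge0\},\qquad{\bf D}={\bf D}^+[t^{-1}]=\{x\,|\,v(x)>-\infty\}.$$
Both are stable under $\varphi$ and $\Gamma$. We show that ${\bf D}$ is a
$(\varphi,\Gamma)$-module over $R$ with ${\bf D}\otimes_RR_n={\bf D}_n$.

{\it Step 1: $\varphi^*{\bf D}\to{\bf D}$ is bijective.} Each $x\in{\bf D}_n$ is uniquely of the
form $x=\sum_{i=0}^{q-1}t^i\varphi(\psi_ix)$ with $\psi_ix\in{\bf D}_n$. Taylor's formula for
polynomials of degree $<q$ gives
$$\varphi(\psi_ix)=\sum_{m=i}^{q-1}\binom{m}{i}(-t)^{m-i}\partial_mx.$$
By Proposition \ref{criterion} (ii) we get $q\,v(\psi_ix)\ge v(x)-(q-1)W$, that is,
\begin{gather}v(\psi_ix)+W\ge\frac{v(x)+W}{q}.\label{contr}\end{gather}
This bound is independent of $n$. So the $\psi_i$ preserve ${\bf D}$, and
${\bf D}=\bigoplus_{i<q}t^i\varphi({\bf D})$.

{\it Step 2: ${\bf D}\to{\bf D}_1$ is surjective.} Let $x_1\in{\bf D}_1$; we may assume
$v(x_1)\ge0$. Fix $n$ and an $E$-linear section $s$ of ${\bf D}_n\to{\bf D}_1$. These are finite
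dimensional normed $E$-vector spaces, so there is a constant $c_n$ with $v(sy)\ge v(y)-c_n$ for all
$y$. As $\psi_0\varphi={\rm id}$, the element $\psi_0^Ns\varphi^N(x_1)$ lifts $x_1$. By formula
(\ref{contr}) its valuation is at least $-W-c_nq^{-N}$. Hence the set of lifts of $x_1$ to
${\bf D}_n$ with valuation $\ge-W-1$ is non-empty. These sets are compact and form a projective
system, whose limit is therefore non-empty.

{\it Step 3: ${\bf D}^+$ is finitely generated, and ${\bf D}\otimes_RR_n={\bf D}_n$.} Let
${\bf D}'$ be constructed from $V^\vee$ in the same way. The pairing of ${\bf D}'$ with ${\bf D}$
takes values in $R((t))$. By Step 2 there are $x_1,\ldots,x_d\in{\bf D}$ and
$x_1^*,\ldots,x_d^*\in{\bf D}'$ which lift dual bases of ${\bf D}_1$ and ${\bf D}_1^\vee$. By
Nakayama's lemma they map to bases of each ${\bf D}_n$ and ${\bf D}_n^\vee$. So the map
$$\iota:{\bf D}\longrightarrow R((t))^d,\qquad x\longmapsto(\langle x_i^*,x\rangle)_i$$
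is injective. It sends ${\bf D}^+$ into $t^{-c}R[[t]]^d$ for some $c$. Thus ${\bf D}^+$ is finitely
generated over the Noetherian ring $R[[t]]$.

Put $Q=\det(\langle x_i^*,x_j\rangle)\in R((t))$. The image of $\iota$ contains $Q\,R((t))^d$, so
$\iota$ becomes bijective after inverting $Q$. We have $Q\equiv1$ modulo ${\mathfrak m}$. Hence $Q$
is a unit in each $R_n((t))$, and ${\bf D}\otimes_RR_n={\bf D}_n$. It also follows that $Q$ is not
a zero divisor in $R((t))$.

{\it Step 4: ${\bf D}$ is projective.} As ${\bf D}[Q^{-1}]$ is free of rank $d$, the Fitting ideal
${\rm Fit}_{d-1}({\bf D})$ vanishes, and $J={\rm Fit}_d({\bf D})$ contains a power of $Q$. By Step
1, $J$ is generated by $\varphi(J)$. The constant coefficient of a power of $Q$ is a unit of $R$,
so $J=R((t))$ by Lemma \ref{const}. Thus ${\bf D}$ is projective of rank $d$.

{\it Step 5: $\Gamma$ acts continuously.} By Proposition \ref{criterion} (ii), for
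$\gamma\in\Gamma^{u+}$ and $x\in{\bf D}$ we have
$$v((\gamma-1)x)\ge v(x)+v(\gamma t-t)-W.$$
So for each $N$, an open subgroup of $\Gamma$ acts trivially on ${\bf D}^+/t^N{\bf D}^+$.\eop

\subsection{The stacks $\X^{\le u}$}

\begin{lem}\label{thick} (a) Let $F\subset F'\subset F''$ be finite Galois extensions of $F$, with
$F''/F'$ abelian of exponent dividing $p$. If $\G_F^{u+}$ fixes $F'$, then $\G_F^{u'+}$ fixes $F''$
for $u'=u+pe/(p-1)$.

(b) Every continuous $\rb:\G_F\to\GL_d(\overline{\mathbb F}_p)$ has $c(\rb)\le u_0$.
\end{lem}

\pf (a) Let $e'$ be the ramification index of $F'/F$. For $s>u$ we have
$\G_F^s=\G_{F'}^{\Psi_{F'/F}(s)}$ and $\Psi_{F'/F}(s)\ge e'(s-u)$. Principal units of $F'$ of level
$>pee'/(p-1)$ are $p$-th powers. By class field theory, $\G_F^s$ therefore fixes $F''$ for $s>u'$.

(b) Wild inertia acts trivially on the factors of a composition series $(V_i)_i$ of $\rb$. Let
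$U_j$ be the group of those $g$ in the image of wild inertia with $(g-1)V_i\subset V_{i-j}$ for all
$i$. It is normal in the image of $\rb$. The quotient $U_j/U_{2j}$ is abelian and killed by $p$,
and $U_j=1$ for $j\ge d$. Starting from $u=0$, apply (a) $\lceil\log_2d\rceil$ times.\eop

We use the following results of \cite{eg}. They carry over to the Lubin-Tate setting by the
isomorphism of stacks in \cite{pham}.

(EG1) The moduli stack of $(\varphi,\Gamma)$-modules of rank $d$ is a Noetherian formal algebraic
stack. Its underlying reduced substack $\X_{\rm red}$ is of finite type, and is equidimensional of
dimension $\delta=[F:\Qp]\,d(d-1)/2$ (Theorem 1.2.1).

(EG2) The framed deformation ring of $\rb$ is versal to this stack at $\rb$, of relative dimension
$d^2$ (Proposition 3.6.3).

(EG3) For each Hodge type $\lambda$ there is a closed algebraic substack $\X^\lambda\subset\X$ of
finite type, whose pull-back to each framed deformation space is the special fibre of the
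crystalline deformation ring of type $\lambda$. For regular $\lambda$ it is equidimensional of
dimension $\delta$ (section 4.8). Each $\rb$ lies on $\X^\lambda$ for some regular $\lambda$
(Theorem 1.2.2).

By (EG1), $\X$ is the union of the infinitesimal neighbourhoods $\X_N$ of $\X_{\rm red}$. These are
algebraic stacks of finite type over $k$, and every morphism from an affine scheme to $\X$ factors
through one of them.

\begin{thm}\label{stack} For each $u\ge0$ there is a unique closed substack $\X^{\le u}$ of $\X$
whose points over finite $k$-algebras are the representations of conductor $\le u$. Each
$\X^{\le u}$ lies in some $\X_N$, and so is algebraic of finite type. Each $\X_N$ lies in some
$\X^{\le u}$. We have $\X_{\rm red}\subset\X^{\le u_0}$.
\end{thm}

\pf An ideal in a $k$-algebra of finite type is determined by the homomorphisms to finite
$k$-algebras which kill it. So for such algebras the ideal $I_u$ of Theorem \ref{closed} is unique,
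and compatible with base change. These ideals define compatible closed substacks of the $\X_N$,
hence $\X^{\le u}$. Uniqueness follows in the same way. Theorem \ref{closed} (b), applied to an
affine smooth cover of $\X_N$, shows $\X_N\subset\X^{\le u}$ for some $u$. Lemma \ref{thick} (b)
shows $\X_{\rm red}\subset\X^{\le u_0}$.

It remains to bound $\X^{\le u}$. By (EG1) it has a smooth cover by ${\rm Spf}(A)$, with $A$
Noetherian and complete with respect to the ideal $J$ defined by $\X_{\rm red}$, and with $A/J$ of
finite type over $k$. We need to see that $J$ is nilpotent. Let $R$ be the completion of $A$ at a
maximal ideal. This ideal contains $J$, so the residue field is finite. The morphism
${\rm Spf}(R)\to\X$ corresponds to a representation of conductor $\le u$. By Theorem \ref{equiv} it
extends to ${\rm Spec}(R)$, and so factors through some $\X_N$. Hence $JR$ is nilpotent. Thus $J$
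is nilpotent at every maximal ideal of the Noetherian ring $A$, and so is nilpotent.\eop

Theorems \ref{equiv} and \ref{stack} together are Theorem A. The criterion for algebraization
extends to all $p$-power torsion coefficients.

\begin{cor} Let $R$ be a complete Noetherian local ring with finite residue field in which $p$ is
nilpotent, and let $\rho:\G_F\to\GL_d(R)$ be continuous. The morphism from ${\rm Spf}(R)$ to the
stack of \cite{eg} defined by $\rho$ extends to ${\rm Spec}(R)$ if and only if $c(\rho)<\infty$.
\end{cor}

\pf Formal points of algebraic stacks of finite type are effective. So the first condition says that
the ideal of $R$ defined by the reduced stack is nilpotent. This depends only on the push-forward of
$\rho$ to $R_{\rm red}$. The same is true for the second condition: apply Lemma \ref{thick} (a) to
the finite quotients of $R$, filtered by the powers of the nilradical of $R$. Neither condition is
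affected by enlarging the residue field. Now use Theorem \ref{equiv}.\eop

\subsection{Deformation rings}

{\sc Proof of Theorem B:} By Theorem \ref{stack} and (EG2), the ring $R_{\rb}^{\le u}$ is versal, of
relative dimension $d^2$, to the algebraic stack $\X^{\le u}$ of finite type. For $u\ge u_0$ this
stack has underlying reduced substack $\X_{\rm red}$. By (EG1) the ring is therefore equidimensional
of dimension $d^2+\delta$.

By (EG3) and Theorem \ref{stack}, each $\X^\lambda$ lies in a nilpotent thickening of
$\X_{\rm red}\subset\X^{\le u}$. So the special fibre of each crystalline deformation ring lies, as
a set, in ${\rm Spec}(R_{\rb}^{\le u})$.

Conversely, let $R$ be a quotient of $R_{\rb}^{\le u}$ which is a domain. Theorem \ref{equiv} gives
a morphism ${\rm Spec}(R)\to\X$. It factors through an irreducible component ${\mathcal C}$ of
$\X_{\rm red}$. Choose an $\overline{\mathbb F}_p$-point of ${\mathcal C}$ which lies on no other
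component. By (EG3) it lies on some $\X^\lambda$ with regular $\lambda$. For dimension reasons
$(\X^\lambda)_{\rm red}$ is a union of components, so it contains ${\mathcal C}$. Hence $R$ is a
quotient of the crystalline deformation ring of type $\lambda$.\eop

\section{Existence of limits}
\label{lim}

Let $\kappa\supset k$ be a field, let $S=\kappa[[\tau]]$ and $L=\kappa((\tau))$, with valuation
$\nu$. The ring $S((t))$ is a principal ideal domain with unit group
$S^\times t^{\mathbb Z}(1+tS[[t]])$.

For $c\in L((t))^\times$ let $\ell(c)$ be the valuation of its lowest non-zero coefficient. The
homomorphism $\ell$ is invariant under $\varphi$ and $\Gamma$.\\

{\bf Definition:} If $\varphi$ has the matrix $A$ in a basis of a $\varphi$-module ${\bf D}$ over
$L$, put $\deg{\bf D}=\ell(\det A)$. A $(\varphi,\Gamma)$-module ${\bf D}$ over $L$ is {\it weakly
admissible} if $\deg{\bf D}=0$ and $\deg{\bf D}'\ge0$ for each $L((t))$-subspace ${\bf D}'$ stable
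under $\varphi$ and $\Gamma$.\\

The degree does not depend on the basis, and is additive in exact sequences. Every $\varphi$-stable
subspace is again a $\varphi$-module, for dimension reasons.

\begin{thm}\label{wa} The functor ${\bf M}\mapsto{\bf M}\otimes_{S((t))}L((t))$ is an equivalence
from the category of $(\varphi,\Gamma)$-modules over $S$, with morphisms
${\rm Hom}(\cdot,\cdot)\otimes_SL$, to the category of weakly admissible $(\varphi,\Gamma)$-modules
over $L$.
\end{thm}

\subsection{$\varphi$-modules over $L$}

We repeatedly use the following observation. If an $n\times n$ matrix $P$ has a pole of order at most
$h\ge0$ at $t=0$, and if $(q-1)N>h$, then $x\mapsto P\varphi(x)$ is a $t$-adic contraction of
$t^NL[[t]]^n$. For $y\in t^NL[[t]]^n$, the equation
\begin{gather}x=y+P\varphi(x)\label{fix}\end{gather}
thus has a unique solution $x\in t^NL[[t]]^n$. If $P$ and $y$ have entries in $S((t))$, so has $x$.

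\begin{lem}\label{mahler} (a) If $P\in M_n(S((t)))$ and $x\in L((t))^n$ satisfy $x=P\varphi(x)$, then
$x\in S((t))[\tau^{-1}]^n$.

(b) Each $\varphi$-module over $L$ has a basis in which the matrix of $\varphi$ lies in
$\GL_d(L[t^{\pm1}])$.

(c) If ${\bf D}$ is weakly admissible, then all its $\varphi$-stable subspaces have degree $\ge0$.
\end{lem}

\pf (a) Write $x=x_0+x_1$ with $x_0\in L[t^{\pm1}]^n$ and $x_1\in t^NL[[t]]^n$, for large $N$. After
scaling by a power of $\tau$, the entries of $x_0$ lie in $S[t^{\pm1}]$. Now $x_1$ solves (\ref{fix})
with $y=P\varphi(x_0)-x_0$.

(b) Each $\epsilon\in1+tL[[t]]$ equals $\eta/\varphi(\eta)$ for
$\eta=\prod_{i\ge0}\varphi^i(\epsilon)$. So after rescaling a basis vector, the matrix $A$ of
$\varphi$ has determinant $at^j$ with $a\in L^\times$. Write $A$ as ${\rm diag}(at^j,1,\ldots,1)$
times a product of elementary matrices, and truncate the entries of the latter at a high order. This
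gives $A_0\in\GL_d(L[t^{\pm1}])$ with $AA_0^{-1}$ arbitrarily close to $1$, while the pole order of
$A_0^{-1}$ stays bounded. The equation $X=(AA_0^{-1}-1)+A\varphi(X)A_0^{-1}$ is then of the form
(\ref{fix}). Its solution yields $U=1+X$ with $U^{-1}A\varphi(U)=A_0$.

(c) As a $\varphi$-module, ${\bf D}$ has finite length. So the degrees of $\varphi$-stable subspaces
take only finitely many values. As
$$\deg({\bf D}'+{\bf D}'')+\deg({\bf D}'\cap{\bf D}'')=\deg{\bf D}'+\deg{\bf D}'',$$
there is a largest one among those of minimal degree. The group $\Gamma$ permutes the
$\varphi$-stable subspaces and preserves degrees, so it stabilizes that one. Hence the minimal degree
is $\ge0$.\eop

\subsection{Passage to the Robba ring}

For $0<s\le\infty$ let $\cR_s$ be the ring of Laurent series over $L$ which converge for
$0<\nu(t)<s$, and let $\cK_s$ be its fraction field. The Robba ring is $\cR=\bigcup_s\cR_s$. Let
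$\cR^{\rm int}\subset\cR^{\rm bd}\subset\cR$ consist of the series with coefficients in $S$, resp.
with bounded coefficients. Let $\cR^+=\cR\cap L[[t]]$ be the ring of functions on the open unit disc.

We recall from section 1 of \cite{ke}, where the characteristic of $L$ is arbitrary, the following
facts. The ring $\cR$ is a B\'ezout domain with unit group $\cR^{\rm bd}-\{0\}$. The ring
$\cR^{\rm int}$ is a discrete valuation ring with uniformizer $\tau$, residue field $\kappa((t))$ and
fraction field $\cR^{\rm bd}$. The degree of a $\varphi$-module over $\cR$ is the valuation of
$\det\varphi$ in $\cR^{\rm bd}$. Saturating a $\varphi$-submodule does not increase its degree.
Finally, Theorem 1.7.1 of \cite{ke} gives:

(K) A $\varphi$-module over $\cR$ of degree $0$, all of whose $\varphi$-submodules have degree $\ge0$,
has a basis in which the matrix of $\varphi$ is invertible over $\cR^{\rm int}$.

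A matrix $A\in\GL_d(L[t^{\pm1}])$ defines a $\varphi$-module ${\bf D}=L((t))^d$ at the centre of the
disc, and a $\varphi$-module ${\bf D}_\cR=\cR^d$ at its boundary. The next Proposition compares them.

\begin{pro}\label{spread} For each saturated $\varphi$-submodule $N$ of ${\bf D}_\cR$ there is a
$\varphi$-stable subspace of ${\bf D}$ with the same rank and the same degree.
\end{pro}

\pf Let $N$ have rank $r\ge1$. Put $n=\binom{d}{r}$ and $P=\wedge^rA$. The line spanned by
$\wedge^rN$ contains a vector $y\in\cK_s^n$, for some $s$, with one coordinate equal to $1$; say
$y_1=1$. We have $\varphi(y)=c'P^{-1}y$ for a scalar $c'$. The first coordinate shows $c'\in\cK_s$.
Hence $\varphi(y)\in\cK_s^n$.

{\it Step 1: continuation to the punctured disc.} We have
$\cR_s=\bigoplus_{0\le i<q}t^i\varphi(\cR_{qs})$, and therefore
$\cK_s=\bigoplus_{0\le i<q}t^i\varphi(\cK_{qs})$. These decompositions are compatible as $s$ varies.
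So $\cK_s\cap\varphi(\cK_s)=\varphi(\cK_{qs})$ inside $\cK_{s/q}$, and $y\in\cK_{qs}^n$. Repeating
the argument, we see that $y$ is meromorphic on the whole punctured disc.

As $L$ is discretely valued, every effective divisor on the punctured disc is the divisor of an
element of $\cR_\infty$, see \cite{la}. Clearing the poles of $y$ we obtain a multiple
$x\in\cR_\infty^n$ of $y$ which vanishes nowhere. Then $P\varphi(x)=cx$, where $c$ has neither zeros
nor poles. Its Newton polygon shows that
$$c\in at^j(1+tS[[t]])\quad\mbox{ for some }a\in L^\times,\ j\in{\mathbb Z}.$$
As $N$ is saturated, $x$ generates $\wedge^rN$. Hence $\deg N=\nu(a)=\ell(c)$.

{\it Step 2: $x$ is meromorphic at $t=0$.} Put $\nu_s(\sum a_it^i)=\min_i(\nu(a_i)+is)$, and for
vectors take the minimum over the coordinates. The matrix $cP^{-1}$ has entries in
$S((t))[\tau^{-1}]$. So there is a constant $c_0\ge0$ with
$$\nu_{qs}(x)=\nu_s(\varphi x)=\nu_s(cP^{-1}x)\ge\nu_s(x)-c_0s\quad\mbox{ for all }s\ge1.$$
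Thus $\nu_{q^m}(x)\ge\nu_1(x)-c_0q^m$ for all $m$. Letting $m$ grow shows that the coefficient of
$t^i$ in $x$ vanishes for $i<-c_0$.

So $x$ has entries in $\cR^+[t^{-1}]$, a subring of both $\cR$ and $L((t))$. It satisfies the
Pl\"ucker relations, hence spans $\wedge^r{\bf D}'$ for a subspace ${\bf D}'\subset{\bf D}$. The
relation $P\varphi(x)=cx$ shows that ${\bf D}'$ is $\varphi$-stable of degree $\ell(c)$.\eop

\begin{pro}\label{model} Let ${\bf D}$ be a $\varphi$-module over $L$ of degree $0$, all of whose
$\varphi$-stable subspaces have degree $\ge0$. Then ${\bf D}$ has a basis in which the matrix of
$\varphi$ lies in $\GL_d(S((t)))$.
\end{pro}

\pf Choose a matrix $A$ as in Lemma \ref{mahler} (b). By Proposition \ref{spread} and (K) there is
$U\in\GL_d(\cR)$ with
$$A_0:=U^{-1}A\varphi(U)\in\GL_d(\cR^{\rm int}).$$
Choose a rational $s>0$ such that $U$ is defined and invertible for $0<\nu(t)\le s$. The rigid
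projective line over $L$ is covered by the two closed discs $\nu(t)\ge s$ and $\nu(t)\le s$. Glue the
trivial bundles on them along the circle $\nu(t)=s$ by means of $U$. By rigid GAGA the resulting
bundle is algebraic, hence trivial over the affine line.

So there are invertible analytic matrices $U_1$ on $\{\nu(t)\ge s\}$ and $U_2$ on
$\{-\infty<\nu(t)\le s\}$ with $U=U_1U_2$ on the circle. The formula $U_1=UU_2^{-1}$ continues $U_1$
to an element of $\GL_d(\cR^+)$. As $U_2^{\pm1}$ converge on the unit circle, we have
$U_2\in\GL_d(\cR^{\rm bd})$.

The subring $S((t))[\tau^{-1}]$ is dense in the discretely valued field $\cR^{\rm bd}$. The lattice
$U_2(\cR^{\rm int})^d$ has a triangular basis with powers of $\tau$ on the diagonal, and we may
approximate the other entries. Hence $U_2=U_3U_4$ with $U_3\in\GL_d(S((t))[\tau^{-1}])$ and
$U_4\in\GL_d(\cR^{\rm int})$. Put $T=U_1U_3\in\GL_d(\cR^+[t^{-1}])$. Then $U=TU_4$, and
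$$T^{-1}A\varphi(T)=U_4A_0\varphi(U_4)^{-1}.$$
The left hand side is invertible over $\cR^+[t^{-1}]$, the right hand side over $\cR^{\rm int}$. The
intersection of these rings is $S((t))$. Viewed in $\GL_d(L((t)))$, the matrix $T$ is the required
change of basis.\eop

\subsection{Conclusion}

{\sc Proof of Theorem \ref{wa}:} Let ${\bf M}$ be a $(\varphi,\Gamma)$-module over $S$ with generic
fibre ${\bf D}$. As $\ell$ vanishes on $S((t))^\times$, we have $\deg{\bf D}=0$. Let
${\bf D}'\subset{\bf D}$ be $\varphi$-stable of rank $r\ge1$. By Lemma \ref{mahler} (b),
$\wedge^r{\bf D}'$ has a generator $x$ with $\varphi x=at^jx$ and $\nu(a)=\deg{\bf D}'$. Suppose that
$\nu(a)<0$. In a basis of $\wedge^r{\bf M}$, the coordinate vector of $x$ then satisfies
$x=P\varphi(x)$ with $P\in\tau M_n(S((t)))$. By Lemma \ref{mahler} (a) we may scale $x$ so that it
lies in $S((t))^n$ and is not divisible by $\tau$. This contradicts $x=P\varphi(x)$. Thus ${\bf D}$
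is weakly admissible.

Full faithfulness follows from Lemma \ref{mahler} (a), applied to internal Homs.

Conversely, let ${\bf D}$ be weakly admissible. By Lemma \ref{mahler} (c) and Proposition
\ref{model}, it has a basis in which $\varphi$ has a matrix $A\in\GL_d(S((t)))$. Let ${\bf M}_0$ be
the $S((t))$-span of this basis. The matrix $G_\gamma$ of $\gamma\in\Gamma$ satisfies
$$G_\gamma=A\,\varphi(G_\gamma)\,\gamma(A)^{-1}.$$
By Lemma \ref{mahler} (a), $\Gamma$ preserves ${\bf M}_0[\tau^{-1}]$. Moreover $X=G_\gamma-1$
satisfies
$$X=(A\gamma(A)^{-1}-1)+A\,\varphi(X)\,\gamma(A)^{-1}.$$
For $\gamma$ close to $1$, both $X$ and $A\gamma(A)^{-1}-1$ are divisible by a high power of $t$. The
equation is then of the form (\ref{fix}), so $X$ has entries in $S[[t]]$. Thus an open subgroup of
$\Gamma$ preserves ${\bf M}_0$.

It follows that ${\bf M}=\sum_{\gamma}\gamma{\bf M}_0$ is a finitely generated $S((t))$-submodule of
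${\bf M}_0[\tau^{-1}]$, hence free of rank $d$. It is stable under $\Gamma$ and generated by
$\varphi({\bf M})$, so $\varphi^*{\bf M}\cong{\bf M}$. Its $t$-adic topology is induced from that of
${\bf D}$, so $\Gamma$ acts continuously. Hence ${\bf M}$ is a $(\varphi,\Gamma)$-module over $S$
with generic fibre ${\bf D}$.\eop

{\sc Proof of Theorem C:} Statement (i) is contained in Theorem \ref{wa}. If $\kappa$ is finite, every
continuous representation over $L$ has a stable $S$-lattice, which has the same conductor. So (ii)
follows by combining Theorem \ref{wa} with Theorem \ref{equiv} for $R=S$.\eop

For $\rho$ of finite conductor over $\kappa[[\tau]]$, with $\kappa$ finite, write
${\bf D}_\eta(\rho)$ for the associated weakly admissible module. Explicitly,
${\bf D}_\eta(\rho)={\bf D}^+\otimes_{S[[t]]}L((t))$, with ${\bf D}^+$ as in the proof of Theorem
\ref{equiv}.

\begin{cor}\label{limits} Let ${\mathcal U}$ be a locally closed substack of $\X_{\rm red}$. A
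representation $\rb:\G_F\to\GL_d(k)$ lies in the closure of ${\mathcal U}$ if and only if, for some
finite extension $\kappa/k$, it has a lift $\rho:\G_F/\G_F^{u_0+}\to\GL_d(\kappa[[\tau]])$ with
${\bf D}_\eta(\rho)\in{\mathcal U}(\kappa((\tau)))$. Every weakly admissible object of
${\mathcal U}(\kappa((\tau)))$ is of the form ${\bf D}_\eta(\rho)$, and it determines the
semisimplification of the reduction of $\rho$.
\end{cor}

\pf A lift as stated gives a morphism ${\rm Spec}(\kappa[[\tau]])\to\X_{\rm red}$, by Theorem
\ref{equiv}. It exhibits $\rb$ as a specialization of a point of ${\mathcal U}$.

Conversely, let $\rb$ lie in the closure of ${\mathcal U}$. Choose a smooth chart of $\X_{\rm red}$
and a closed point above $\rb$. This point lies in the closure of the preimage of ${\mathcal U}$. If
it lies in the preimage itself, take the constant lift. Otherwise choose an integral curve through it
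whose generic point lies in the preimage, normalize, and complete. This gives a
$\kappa[[\tau]]$-point of $\X_{\rm red}$, whose representation has conductor $\le u_0$ by Theorem
\ref{stack}.

The last sentence follows from Theorem C and the Brauer--Nesbitt theorem.\eop

{\bf Remark:} Take for ${\mathcal U}$ a dense open substack of the component labelled by a Serre
weight, for example the one of \cite{eg} which consists of maximally non-split extensions of
characters. Corollary \ref{limits} then expresses the geometric Serre weights of $\rb$ through the
lifts of $\rb$ of finite conductor in characteristic $p$. If ${\bf D}$ has a unique composition
series, with factors of rank one on which $\varphi$ acts by $a_1,\ldots,a_d\in L^\times$ (beginning
with the subobject), then it has a limit if and only if
$$\nu(a_1\cdots a_i)\ge0\quad\mbox{ for }1\le i<d,\qquad\nu(a_1\cdots a_d)=0.$$

\end{document}
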